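# The large-N limit of the log-Sobolev constant of mean-field particle systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Delgadino, Gvalani, Pavliotis and Smith conjectured that the log-Sobolev constant of $N$ weakly interacting diffusions converges to the entropy–dissipation constant of the McKean–Vlasov equation. We identify the limit for a class of pair interactions that allows singular forces and reflection in non-convex domains, with no smallness or convexity assumption. When the free energy has a unique minimiser, the conjecture is true for exchangeable laws. For arbitrary laws the limit is a multi-species version of the conjectured constant, which can be strictly smaller. A uniform log-Sobolev inequality holds exactly when the McKean–Vlasov equation has a single stationary state and that state is non-degenerate. We compute the limit for the mean-field $O(n)$ models.

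## 1. Introduction

### 1.1 Setting

Let $D$ be a connected open subset of a complete Riemannian manifold of dimension $d\ge1$, whose boundary is empty or locally a Lipschitz graph. Let $m=e^{-V}dx$ be a probability measure on $D$, with $V$ bounded on bounded sets. Let $W$ be a symmetric function on $D^2$. We write $m^n=m^{\otimes n}$ and $W\nu(x)=\int W(x,y)\nu(dy)$.

For a probability measure $Q$ on $D^n$ with positive density, let $H^1(Q)=\{g\in W^{1,1}_{\rm loc}: g,|\nabla g|\in L^2(Q)\}$. For a probability measure $P=fQ$ put
$$H(P|Q)=\int\log f\,dP,\qquad I(P|Q)=\int|\nabla\log f|^2dP=4\int|\nabla\sqrt f|^2dQ,$$
with $I=\infty$ unless $\sqrt f\in H^1(Q)$. The log-Sobolev inequality LSI$(\rho)$ for $Q$ states that $2\rho H(\cdot|Q)\le I(\cdot|Q)$.

The Gibbs measure
$$M_N\propto\exp\Big(-\frac1N\sum_{i<j}W(x_i,x_j)\Big)m^N$$
is reversible for the reflecting particle system, understood through its Dirichlet form,
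$$dX^i_t=-\nabla V(X^i_t)\,dt-\frac1N\sum_{j\ne i}\nabla_xW(X^i_t,X^j_t)\,dt+\sqrt2\,dB^i_t+\mathbf n(X^i_t)\,dl^i_t .$$
The optimal rates of entropy decay, for all initial laws and for exchangeable ones, are $2\lambda_N$ and $2\lambda_N^{\rm s}$, where
$$\lambda_N=\inf_{P}\frac{I(P|M_N)}{2H(P|M_N)},\qquad \lambda_N^{\rm s}=\inf_{P\text{ exchangeable}}\frac{I(P|M_N)}{2H(P|M_N)} .$$
All infima of such ratios run over measures with finite Fisher information and non-zero denominator.

The limiting McKean–Vlasov equation has free energy and dissipation
$$\mathcal F(\nu)=H(\nu|m)+\tfrac12\iint W\,d\nu\,d\nu-c_0,\qquad \mathcal I(\nu)=\int\Big|\nabla\log\frac{d\nu}{dm}+\nabla W\nu\Big|^2d\nu,$$
where $c_0$ is chosen so that $\min\mathcal F=0$. Its Polyak–Łojasiewicz constant is
$$\lambda=\inf_\nu\frac{\mathcal I(\nu)}{2\mathcal F(\nu)} .$$

Call $h\in H^1(Q)$ **$Q$-tame** if for every $\varepsilon>0$ there is $C_\varepsilon$ such that
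$$\int|\nabla h|^2g^2dQ\le\varepsilon\int|\nabla g|^2dQ+C_\varepsilon\int g^2dQ,\qquad g\in H^1(Q).\tag{1}$$
Our only hypotheses are:

**(H1)** $m$ satisfies an LSI.

**(H2)** $W$ is $m^2$-tame.

They hold in the following cases, where $W$ is weakly differentiable and $p>d\vee2$.

* $D$ is a closed manifold or a bounded Lipschitz domain, $V$ is bounded, and $\sup_y\|\nabla_xW(\cdot,y)\|_{L^p}<\infty$. This follows from the Hölder and Sobolev inequalities.
* $D=\mathbb R^d$, $V\in C^2$ is uniformly convex outside a compact set, $\Delta V\le\frac14|\nabla V|^2+C$, and $|\nabla_xW|\le k_1+k_2$. Here $\sup_{y,z}\|k_1(\cdot,y)\|_{L^p(B(z,1))}<\infty$, and $k_2\le\varepsilon(|\nabla V(x)|+|\nabla V(y)|)+C_\varepsilon$ for every $\varepsilon$. To check (H2), use also $\int|\nabla g|^2dm=\int\big(|\nabla v|^2+(\frac14|\nabla V|^2-\frac12\Delta V)v^2\big)dx$ for $v=ge^{-V/2}$. This case includes the quartic double well with quadratic interaction at every temperature.

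### 1.2 Previous results

F.-Y. Wang [FW] proved exponential ergodicity for reflecting McKean–Vlasov SDEs with $L^p$ drifts when the dependence on the law is small. His results in entropy require a convex domain and dissipativity. For gradient systems one wants to know exactly when exponential ergodicity holds uniformly in $N$, and at what rate.

The bound $\limsup\lambda_N\le\lambda$ appears in [GLWZ, DGPS]. Delgadino, Gvalani, Pavliotis and Smith [DGPS] conjectured that
$$\lim_{N\to\infty}\lambda_N=\lambda .\tag{2}$$
A finite-dimensional analogue is proved in [CS]. The main results towards (2) are the following.

* Uniform LSIs are known for weak interaction [GLWZ, DGPS], for flat-convex energies [SW1, CNZ], and under a condition on a coarse-grained free energy [BB, BBD]. For Coulomb gases see [R, GLNW].
* S. Wang [SW2] proved large-scale, that is defective, inequalities with near-optimal constants for regular interactions.
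* Monmarché [M] proved that $\lambda>0$ and uniqueness of the minimiser imply $\liminf\lambda_N>0$, for regular energies that are flat-convex up to a finite-dimensional part. He showed by example that uniqueness is needed. He left the equality (2) open, noting that it is known only for toy models.

### 1.3 New results

A **mixture** $\boldsymbol\nu=(p_\alpha,\nu_\alpha)$ is a finite family of probability measures of finite Fisher information, with positive weights summing to one. Put $\bar\nu=\sum p_\alpha\nu_\alpha$ and
$$\mathcal F(\boldsymbol\nu)=\sum_\alpha p_\alpha H(\nu_\alpha|m)+\tfrac12\iint W\,d\bar\nu\,d\bar\nu-c_0,\qquad \mathcal I(\boldsymbol\nu)=\sum_\alpha p_\alpha\int\Big|\nabla\log\frac{d\nu_\alpha}{dm}+\nabla W\bar\nu\Big|^2d\nu_\alpha .$$
Define
$$\Lambda=\inf_{\boldsymbol\nu}\frac{\mathcal I(\boldsymbol\nu)}{2\mathcal F(\boldsymbol\nu)}\le\lambda .$$

**Theorem 1.** *Assume (H1) and (H2). If $\mathcal F$ has a unique minimiser, then*
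$$\lim_{N\to\infty}\lambda_N^{\rm s}=\lambda,\qquad \lim_{N\to\infty}\lambda_N=\Lambda .$$
*Otherwise both limits are $0$.*

A measure $\mu$ of finite Fisher information is *stationary* if $\mathcal I(\mu)=0$. It is *non-degenerate* if $\int g^2d\mu+\iint W(x,y)g(x)g(y)\,d\mu\,d\mu>0$ for every non-zero centred $g\in L^2(\mu)$.

**Theorem 2.** *Under (H1) and (H2), the following are equivalent.*

1. $\inf_N\lambda_N>0$.
2. $\inf_N\lambda_N^{\rm s}>0$.
3. *$\mathcal F$ has a unique minimiser and $\lambda>0$.*
4. *There is exactly one stationary measure, and it is non-degenerate.*

*They hold, whatever the strength of the interaction, if $\iint W\,d(\sigma-\nu)^{\otimes2}\ge0$ for all $\sigma,\nu$ of finite entropy.*

**Theorem 3.** *Let $D=\mathbb S^{n-1}$ with $n\ge2$, let $m$ be uniform, and let $W(x,y)=-\beta\,x\cdot y$ with $\beta\in\mathbb R$. Then*
$$\lim_N\lambda_N=(n-1)\min\{1,(1-\beta/n)_+\},$$
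*and $\lambda_N^{\rm s}$ has the same limit if $\beta\ge0$. For $n=2$ and $\beta=-1$ the minimiser is unique, but*
$$\lim_N\lambda_N=1<\tfrac{18}{17}\le\lambda .$$

Thus (2) as originally stated can fail even for a smooth, strictly convex free energy. Theorem 1 gives its correct forms.

We treat only pair interactions of gradient type. Hypothesis (H2) excludes Coulomb singularities in $d\ge2$, and forces that grow as fast as the confining force.

**Method.** We reveal the particles in random order and apply the nonlinear inequality to the conditional law of an unrevealed particle. Replacing empirical measures by conditional laws is the idea of [SW2]. By itself it leaves a defect of order one, due to Gaussian fluctuations. The main step here, Proposition 8, accounts for these fluctuations exactly, using a discrete analogue of the Föllmer drift (compare [ELS]). The defect then tends to zero, and Lemma 10 removes it with asymptotically no loss in the constant.

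## 2. Preliminaries and upper bounds

We use these standard facts [BGL, Ch. 5]. LSI$(\rho)$ tensorises and implies the Poincaré inequality $\rho\operatorname{Var}g\le\int|\nabla g|^2$. A defective inequality $H\le C(1+I)$ together with a Poincaré inequality implies an LSI (Rothaus). We also use Pinsker's inequality and the entropy inequality $\int u\,dP\le H(P|Q)+\log\int e^udQ$.

**Lemma 1** (Herbst's argument). *Let $Q$ satisfy LSI$(\rho)$. Let $U\in H^1(Q)$ satisfy $\int|\nabla U|^2dP\le aI(P|Q)+b$ for all $P$. If $as^2\le\frac12$, then*
$$\log\int e^{s(U-Q(U))}dQ\le bs^2/\rho,$$
*and $Q_s\propto e^{sU}Q$ has $I(Q_s|Q)\le2bs^2$.*

*Proof.* For bounded $U$, the finite quantity $I(Q_s|Q)=s^2\int|\nabla U|^2dQ_s$ is at most $\frac12I(Q_s|Q)+bs^2$. So $I(Q_s|Q)\le 2bs^2$, and
$$\frac{d}{ds}\Big(\frac1s\log\int e^{sU}dQ\Big)=\frac{H(Q_s|Q)}{s^2}\le\frac b\rho .$$
Integrate in $s$. For general $U$, truncate and use Fatou's lemma. ∎

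In particular, tame functions have all exponential moments. If $Q(U)=0$ and $a=b=\eta^2$, taking $s=\pm1/(2\eta)$ and using the entropy inequality gives
$$\int|U|\,dP\le C(\rho)\,\eta\,(1+I(P|Q)).\tag{3}$$

**Lemma 2.** *Let $h$ be $m^n$-tame and let $Q=\psi^2m^n$ with $\psi\propto e^{-h/2}$. Then $g\mapsto g\psi$ is an isomorphism $H^1(Q)\to H^1(m^n)$, the embedding $H^1(Q)\subset L^2(Q)$ is compact, and $Q$ satisfies an LSI.*

*Proof.* By Lemma 1, $\psi^{\pm1}\in H^1(m^n)$. If $u=g\psi\in H^1(m^n)$, then $\psi\nabla g=\nabla u+\frac12u\nabla h$, and (1) shows that the two $H^1$ norms are equivalent. Every bounded $g\in H^1(Q)$ has $g\psi\in H^1(m^n)$, and truncation extends this to all $g\in H^1(Q)$.

A bounded sequence in $H^1(m^n)$ has an a.e. convergent subsequence, by Rellich's theorem on balls. Its squares are uniformly integrable by (H1). This gives compactness. Since $D$ is connected, $Q$ satisfies a Poincaré inequality. Finally,
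$$H(P|Q)\le2H(P|m^n)+C\le C(1+I(P|Q)),$$
and Rothaus' lemma applies. ∎

The lemma applies to $M_N$, so $\lambda_N>0$ for each $N$. It also shows that finiteness of Fisher information is the same for all these reference measures, and that $m^n$-tame functions are $Q$-tame.

If $\nu=fm$ with $f\in L^2(m)$ or $\sqrt f\in H^1(m)$, then $W\nu$ is $m$-tame. To see this, use Cauchy–Schwarz and test (H2) on $g(x)$ or on $g(x)\sqrt{f(y)}$ respectively.

**Lemma 3.** *Let $u$ be bounded and Lipschitz. Every minimising sequence of $\nu\mapsto\mathcal F(\nu)-\nu(u)$ has a subsequence converging weakly in $L^1(m)$ to a minimiser. Every minimiser has finite Fisher information and satisfies $\nu\propto e^{u-W\nu}m$.*

*Proof.* Since $W$ has all exponential moments,
$$\iint|W|\,d\nu\,d\sigma\le\varepsilon H(\nu|m)+\varepsilon H(\sigma|m)+C_\varepsilon.\tag{4}$$
So minimising sequences have bounded entropy and are weakly precompact in $L^1(m)$. On entropy balls the interaction energy is weakly sequentially continuous, being a uniform limit of energies with truncated kernels. Entropy is lower semicontinuous. This proves the first claim.

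Let $\nu$ be a minimiser. By (4) and duality, $W\nu$ has all exponential moments under $m$. Hence $\hat\nu\propto e^{u-W\nu}m$ has density in $L^2(m)$. By convexity of entropy, moving from $\nu$ to $(1-t)\nu+t\hat\nu$ changes the functional by at most $-tH(\nu|\hat\nu)+O(t^2)$. Thus $\nu=\hat\nu$. Then $W\nu$ is tame, and Lemma 1 gives finite Fisher information. ∎

**Proposition 4.** *We have $\limsup\lambda_N^{\rm s}\le\lambda$ and $\limsup\lambda_N\le\Lambda$. If $\mathcal F$ has more than one minimiser, then $\lambda_N\le\lambda_N^{\rm s}\to0$.*

*Proof.* Given $\boldsymbol\nu$, let $P_N$ be a product measure with $p_\alpha N+O(1)$ factors equal to $\nu_\alpha$. By (H2), $\nabla W\in L^2(\nu_\alpha\otimes\nu_{\alpha'})$. The law of large numbers gives $I(P_N|M_N)/N\to\mathcal I(\boldsymbol\nu)$.

Test the Gibbs variational principle on $\mu^N$, with $\mu$ a minimiser. It bounds the logarithm of the normalising constant of $M_N$ below by $-Nc_0-O(1)$. Hence $\liminf H(P_N|M_N)/N\ge\mathcal F(\boldsymbol\nu)$. For a single measure, $P_N$ is exchangeable. Both upper bounds follow.

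Suppose $\lambda_N^{\rm s}\ge\lambda_0>0$ along a subsequence. For any minimiser $\mu$ we have $I(\mu^N|M_N)=o(N)$, so $H(\mu^N|M_N)=o(N)$. Let $u$ be bounded and $L$-Lipschitz, and put $U=\sum_iu(x_i)$. The proof of Lemma 1 uses only the tilts of $M_N$ by $U$, which are exchangeable. So
$$s\big(\mu(u)-M_N(U)/N\big)\le o(1)+L^2s^2/\lambda_0\qquad\text{for all }s\in\mathbb R .$$
Thus $\mu(u)=\lim M_N(U)/N$ along the subsequence, which determines $\mu$. ∎

## 3. Reduction to finite rank

Fix a minimiser $\mu$. By Lemmas 2 and 3 it satisfies LSI$(\rho)$ for some $\rho>0$. Centre the kernel:
$$w(x,y)=W(x,y)-W\mu(x)-W\mu(y)+\mu(W\mu).$$
For a mixture put $f_\alpha=d\nu_\alpha/d\mu$, $H(\boldsymbol\nu)=\sum p_\alpha H(\nu_\alpha|\mu)$ and $I(\boldsymbol\nu)=\sum p_\alpha I(\nu_\alpha|\mu)$. Since $\mu\propto e^{-W\mu}m$,
$$\mathcal F(\boldsymbol\nu)=H(\boldsymbol\nu)+\tfrac12\iint w\,d\bar\nu\,d\bar\nu,\qquad \mathcal I(\boldsymbol\nu)=\sum_\alpha p_\alpha\int|\nabla\log f_\alpha+\nabla w\bar\nu|^2d\nu_\alpha .$$
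With $U_N[k]=\frac1N\sum_{i<j}k(x_i,x_j)$, we also have
$$M_N=Z_N^{-1}e^{-U_N}\mu^N,\qquad U_N=U_N[w]-\frac1N\sum_i\big(W\mu(x_i)-\mu(W\mu)\big).$$

From now on $P=f\mu^N$ has finite Fisher information, and $J=I(P|\mu^N)$. For a function or vector field $b$ on $D^2$, let $\|b\|_*$ be the norm of multiplication by $b$ from $H^1(\mu^2)$ to $L^2(\mu^2)$.

**Lemma 5.** *For every $\varepsilon>0$ there is a kernel $w_\varepsilon(x,y)=\langle\varphi(x),A\varphi(y)\rangle$ with $\|\nabla_x(w-w_\varepsilon)\|_*\le\varepsilon$. Here $A$ is a diagonal $r\times r$ matrix, and $\varphi:D\to\mathbb R^r$ is bounded and Lipschitz, with $\mu(\varphi)=0$ and $\mu(\varphi\varphi^T)=\mathrm{Id}$.*

*Proof.* By Lemma 2, replacing $\mu$ by $m$ gives an equivalent norm. Call $b$ compact if its multiplication operator is compact. By the compact embedding and (1), bounded fields and $\nabla W$ are compact. If $b$ is compact and $\theta_j\to0$ boundedly and a.e., then $\|\theta_jb\|_*\to0$. In particular, compact fields are $\|\cdot\|_*$-limits of bounded ones.

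We first approximate $W$, in the seminorm $\|\nabla\cdot\|_*$, by sums of products of smooth compactly supported functions on the ambient manifold. By truncation, cutoff and a partition of unity, we may assume that $W$ is bounded and compactly supported in a product of two coordinate patches. In each patch, $D$ is either the whole patch or a Lipschitz epigraph.

In these coordinates $m^2$ is comparable to Lebesgue measure, and $H^1$ functions extend across the boundary. Small translations in some open cone map $D^2$ into itself. These translations are therefore uniformly bounded for $\|\cdot\|_*$ on fields with the given support. So are mollifications by kernels supported in the cone.

Mollifications of a bounded field converge boundedly and a.e., hence in $\|\cdot\|_*$. By density, those of $\nabla W$ converge in $\|\cdot\|_*$ as well. The mollified $W$ is the restriction of a smooth compactly supported function, which is a $C^1$ limit of sums of products.

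Now symmetrise, centre in both variables, and diagonalise. Centring at most doubles $\|\nabla_x\cdot\|_*$, by Jensen's inequality. ∎

**Lemma 6.** *Let $k\in H^1(\mu^2)$ be symmetric and centred in each variable, and let $b=\nabla_xk$. Then*
$$\int|\nabla U_N[k]|^2dP\le C(\rho)\,\|b\|_*^2\,(1+J).$$

*Proof.* Let $g=\sqrt f$ and $b_{ij}=b(x_i,x_j)$. Let $E_j$ denote integration of $x_j$ against $\mu$, and put $g_{ij}=E_iE_jg$. Norms are in $L^2(\mu^N)$. We must bound $N^{-2}\sum_i\|\sum_{j\ne i}b_{ij}g\|^2$.

By the Poincaré inequality in $(x_i,x_j)$,
$$\|b_{ij}(g-g_{ij})\|^2\le C\|b\|_*^2\big(\|\nabla_ig\|^2+\|\nabla_jg\|^2\big).$$
By Cauchy–Schwarz, the terms $g-g_{ij}$ contribute at most $C\|b\|_*^2\|\nabla g\|^2$.

Since $E_jb_{ij}=0$, for distinct $i,j,l$ we have
$$\langle b_{ij}g_{ij},b_{il}g_{il}\rangle=\langle b_{ij}(1-E_l)g_{ij},\,b_{il}(1-E_j)g_{il}\rangle\le\rho^{-1}\|b\|^2\|\nabla_lg\|\,\|\nabla_jg\| .$$
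Also $\|b_{ij}g_{ij}\|\le\|b\|\le\|b\|_*$. Hence $\|\sum_{j\neq i}b_{ij}g_{ij}\|^2\le N\|b\|_*^2(1+\rho^{-1}\|\nabla g\|^2)$. Sum over $i$ and divide by $N^2$. ∎

For $(\varphi,A)$ as in Lemma 5, put $y=\bar\nu(\varphi)$ and $S=N^{-1/2}\sum_i\varphi(x_i)$. Define
$$\mathcal F_A(\boldsymbol\nu)=H(\boldsymbol\nu)+\tfrac12\langle y,Ay\rangle,\qquad \mathcal I_A(\boldsymbol\nu;s)=\sum_\alpha p_\alpha\int|\nabla\log f_\alpha+(As)\cdot\nabla\varphi|^2d\nu_\alpha,$$
$$\mathcal I_A(\boldsymbol\nu)=\mathcal I_A(\boldsymbol\nu;y),\qquad U_N^A=\tfrac12\big(\langle S,AS\rangle-\operatorname{tr}A\big),\qquad I_A(P)=\int|\nabla\log f+\nabla U_N^A|^2dP .$$

In the rest of this section, $C$ does not depend on $\varepsilon$. Apply Lemma 6 and (3) to $k=w-w_\varepsilon$ and $P=\bar\nu^N$, divide by $N$, and let $N\to\infty$. Since $I(\bar\nu|\mu)\le I(\boldsymbol\nu)$, we obtain
$$\big|\sqrt{\mathcal I}-\sqrt{\mathcal I_A}\big|\le\|\nabla(w-w_\varepsilon)\bar\nu\|_{L^2(\bar\nu)}\le C\varepsilon\sqrt{I(\boldsymbol\nu)},\qquad|\mathcal F-\mathcal F_A|\le C\varepsilon I(\boldsymbol\nu).\tag{5}$$
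Fixing one $\varepsilon$ and using Pinsker's inequality gives
$$\mathcal F(\boldsymbol\nu)+\mathcal I(\boldsymbol\nu)\le C\,I(\boldsymbol\nu).\tag{6}$$

Next, $U_N-U_N^A=U_N[w-w_\varepsilon]-\frac1N\sum_i\gamma(x_i)$, where
$$\gamma=W\mu-\mu(W\mu)+\tfrac12(\langle\varphi,A\varphi\rangle-\operatorname{tr}A)$$
is centred and $\mu$-tame. The squared gradient of $\frac1N\sum_i\gamma(x_i)$ has $P$-integral at most $C_\varepsilon(N+J)/N^2$. So Lemma 6 and (3) give, for $N\ge N(\varepsilon)$,
$$\big|\sqrt{I(P|M_N)}-\sqrt{I_A(P)}\big|\le C\varepsilon\sqrt{1+J},\qquad\int|U_N-U_N^A|\,dP\le C\varepsilon(1+J).\tag{7}$$

**Lemma 7.** *Suppose $\mu$ is the unique minimiser and $\lambda>0$. Then there is $\kappa\in(0,1]$ such that $\mathcal I(\boldsymbol\nu)\ge\kappa I(\boldsymbol\nu)$ for all mixtures, and $1+w\ge\kappa$ as an operator on $L^2(\mu)$. In particular $\Lambda>0$.*

*Proof.* Let $u$ be bounded, $L$-Lipschitz and $\mu$-centred. Put $p(s)=\max_\nu[s\nu(u)-\mathcal F(\nu)]$, attained at $\nu_s$. The function $p$ is convex, with $p'(s)=\nu_s(u)$ a.e. By Lemma 3 and uniqueness, $\nu_s(u)\to0$ as $s\to0$. So $0\le p(s)\le s\nu_s(u)=o(s)$.

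Lemma 3 also gives $\mathcal I(\nu_s)\le s^2L^2$. Therefore $(p(s)/s)'=\mathcal F(\nu_s)/s^2\le L^2/(2\lambda)$ a.e., and $p(s)\le s^2L^2/(2\lambda)$. Optimising in $s$,
$$\mathcal F(\nu)\ge\lambda\,\nu(u)^2/(2L^2)\quad\text{for all }\nu.\tag{8}$$

For a fixed small $\varepsilon$, (5) gives $\sqrt{I(\boldsymbol\nu)}\le2\sqrt{\mathcal I(\boldsymbol\nu)}+C_\varepsilon|y|$. By (8) and Jensen's inequality,
$$|y|^2\le C_\varepsilon\mathcal F(\bar\nu)\le C_\varepsilon\mathcal I(\bar\nu)\le C_\varepsilon\mathcal I(\boldsymbol\nu).$$
This proves the first claim, and (6) then gives $\Lambda>0$.

Insert $\nu=(1+tg)\mu$ in (8), with $g$ bounded and centred, and let $t\to0$. This gives $\langle g,(1+w)g\rangle\ge\lambda\langle g,u\rangle^2/L^2$, which extends to all centred $g\in L^2(\mu)$. As $u$ is arbitrary and $w$ annihilates constants, $1+w$ is positive and injective. As $w$ is Hilbert–Schmidt, $1+w$ is bounded below by a positive constant. ∎

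## 4. The main estimate

In this section $(\varphi,A)$ is fixed with $1+A>0$, and constants may depend on it. We treat two cases together. In the *labelled case*, $P$ is arbitrary and hypotheses are assumed for all mixtures. In the *exchangeable case*, $P$ is exchangeable and hypotheses are assumed only for single measures. Put
$$Z_A=e^{\operatorname{tr}A/2}\det(1+A)^{-1/2}.$$

**Proposition 8.**

*(a) If $\mathcal I_A\ge\kappa I$ with $\kappa\in(0,1]$, then $\sqrt{\kappa J}\le\sqrt{I_A(P)}+C$.*

*(b) If $\mathcal I_A\ge2\ell\mathcal F_A$ with $\ell>0$, then there is a sequence $\delta_N\to0$, independent of $P$, such that*
$$2\ell\Big(H(P|\mu^N)+\int U_N^A\,dP+\log Z_A\Big)\le I_A(P)+\delta_N(1+J).$$

We first extend the hypothesis of (b) to a field $As$ that is not self-consistent.

**Lemma 9.** *Assume $\mathcal I_A\ge2\ell\mathcal F_A$. For $s\in\mathbb R^r$ put $z=y+As$ and $q=I(\boldsymbol\nu)+|s-y|^2$. Then*
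$$\mathcal I_A(\boldsymbol\nu;s)\ge2\ell\Big(H(\boldsymbol\nu)-\tfrac12|y|^2+\tfrac12\langle z,(1+A)^{-1}z\rangle\Big)-C|s-y|\,q^{3/4}.$$

*Proof.* For $s=y$ this is the hypothesis. We have $H(\boldsymbol\nu)+|y|^2\le Cq$. So replacing $y$ by $s$ in the field changes the left side and the bracket by $O(|s-y|\sqrt q)$. This proves the lemma when $q\ge q_0$, for any fixed $q_0>0$.

Let $q<q_0$, with $q_0$ small. Put $\vartheta=(1+A)^{-1}A(s-y)$. Then
$$(1+A)(y+\vartheta)=z,\qquad\vartheta+A(y+\vartheta)=As,\qquad|\vartheta|\le C|s-y|\le C\sqrt q .$$
Let $\psi_\alpha=\vartheta\cdot(\varphi-\nu_\alpha(\varphi))$, so that $|\psi_\alpha|\le\frac12$. Let $\tilde{\boldsymbol\nu}$ have components $(1+\psi_\alpha)\nu_\alpha$ and the same weights.

By Pinsker's inequality, $\sum p_\alpha\operatorname{Cov}_{\nu_\alpha}(\varphi)=\mathrm{Id}+O(\sqrt q)$. Hence $\tilde y=y+\vartheta+O(|\vartheta|\sqrt q)$.

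The function $f_\alpha\log f_\alpha-f_\alpha+1$ is non-negative, with $\mu$-integral $H(\nu_\alpha|\mu)$. Therefore
$$\int\psi_\alpha f_\alpha\log f_\alpha\,d\mu=\vartheta\cdot\nu_\alpha(\varphi)+O\big(|\vartheta|H(\nu_\alpha|\mu)\big).$$
Expanding $(1+\psi_\alpha)\log(1+\psi_\alpha)$ then gives $H(\tilde{\boldsymbol\nu})=H(\boldsymbol\nu)+\vartheta\cdot y+\frac12|\vartheta|^2+O(|\vartheta|q)$. Consequently,
$$\mathcal F_A(\tilde{\boldsymbol\nu})=H(\boldsymbol\nu)-\tfrac12|y|^2+\tfrac12\langle z,(1+A)^{-1}z\rangle+O(|\vartheta|q).$$

Uniformly on $D$,
$$\nabla\log\tilde f_\alpha+(A\tilde y)\cdot\nabla\varphi=\nabla\log f_\alpha+(As)\cdot\nabla\varphi+O(|\vartheta|\sqrt q).$$
Also $\tilde f_\alpha\le(1+C|\vartheta|)f_\alpha$ and $\mathcal I_A(\boldsymbol\nu;s)\le Cq$. Thus $\mathcal I_A(\tilde{\boldsymbol\nu})\le\mathcal I_A(\boldsymbol\nu;s)+C|\vartheta|q$. Apply the hypothesis to $\tilde{\boldsymbol\nu}$. ∎

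### Proof of Proposition 8

**Step 1: revealing the particles.** Let $X\sim P$, let $\pi$ be an independent uniform permutation, and put $Y_k=X_{\pi(k)}$. Let $\mathcal G_k$ be generated by $(\pi(j),Y_j)_{j\le k}$.

For $0\le k<N$, let $\boldsymbol\nu_k$ be the equally weighted mixture of the laws $\nu_{k,i}=\operatorname{Law}(X_i|\mathcal G_k)$, over the $N-k$ unrevealed labels $i$. In the exchangeable case these laws coincide, so $\boldsymbol\nu_k$ is a single measure. In both cases $\bar\nu_k=\operatorname{Law}(Y_j|\mathcal G_k)$ for every $j>k$.

Put $h_k=\mathbb EH(\boldsymbol\nu_k)$. The chain rule gives
$$H(P|\mu^N)=\sum_{k=0}^{N-1}h_k .$$
Let $\xi=\nabla_{\pi(N)}\log f(X)$. Then
$$J=N\mathbb E|\xi|^2,\qquad I_A(P)=N\mathbb E\big|\xi+N^{-1/2}(AS)\cdot\nabla\varphi(Y_N)\big|^2 .$$
The score of a marginal is the conditional expectation of the score, so
$$\xi_k:=\mathbb E[\xi\,|\,\mathcal G_k,\pi(N),Y_N]=\nabla\log\frac{d\nu_{k,\pi(N)}}{d\mu}(Y_N).$$
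Hence, for any bounded $\mathcal G_k$-measurable vector $s$,
$$\mathbb E|\xi+(As)\cdot\nabla\varphi(Y_N)|^2=\mathbb E|\xi-\xi_k|^2+\mathbb E\,\mathcal I_A(\boldsymbol\nu_k;s).\tag{9}$$
Taking $s=0$ gives $2\rho Nh_k\le N\mathbb EI(\boldsymbol\nu_k)\le J$.

Put $t_k=k/N$ and $y_k=\bar\nu_k(\varphi)$, and define
$$v_k=\sqrt N\,y_k,\qquad B_k=N^{-1/2}\sum_{j\le k}\varphi(Y_j),\qquad s_k=\mathbb E[S|\mathcal G_k]=B_k+(1-t_k)v_k,\qquad z_k=v_k+As_k .$$
Since $y_k=\mathbb E[\varphi(Y_N)|\mathcal G_k]$, the sequences $v_k,s_k,z_k$ are martingales for $k<N$.

Pinsker's inequality gives $\mathbb E|v_k|^2\le CJ$. The sequence $B_k-\frac1N\sum_{j<k}v_j$ is a martingale with increments $O(N^{-1/2})$. Therefore
$$\mathbb E|B_k|^2+\mathbb E|S|^2+\mathbb E|z_k|^2+I_A(P)\le C(1+J).\tag{10}$$

**Step 2: sampling estimates and proof of (a).** Put $\Gamma_k=B_k-t_kS$. Given $X$, the vector $-\sqrt N\,\Gamma_k$ is a centred sum of $N-k$ samples drawn without replacement from a bounded population. Hoeffding's comparison with independent sampling [H, Theorem 4] gives $\|\Gamma_k\|_4\le C\sqrt{1-t_k}$. From the definitions,
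$$t_k(S-s_k)=\mathbb E[\Gamma_k|\mathcal G_k]-\Gamma_k,\qquad(1-t_k)(s_k-v_k)=\mathbb E[\Gamma_k|\mathcal G_k].$$
Thus, for every $P$ and $0<k<N$,
$$\|S-s_k\|_4\le C\frac{\sqrt{1-t_k}}{t_k},\qquad\|s_k-v_k\|_4\le\frac C{\sqrt{1-t_k}}.\tag{11}$$

For (a), take $k=\lfloor N/2\rfloor$ and $s=y_k$ in (9). The right side is at least $\mathbb E|\xi-\xi_k|^2+\kappa\mathbb E|\xi_k|^2\ge\kappa J/N$. By (11), $\|S-v_k\|_2\le C$. The triangle inequality gives (a).

For (b), fix $c\in(0,\frac14)$, let $N\ge1/c$, and put $K=\lfloor(1-c)N\rfloor$. Only constants written $C_c$ depend on $c$.

**Step 3: the entropy.** Put $e_k=Nh_k-\frac12\mathbb E|v_k|^2$. We claim that
$$e_k\le e_K+C_cN^{-1/2}(1+J)\qquad\text{for }cN\le k\le K.\tag{12}$$

Let $\sigma_k=\nu_{k,\pi(N)}$. Since $\sigma_k=\mathbb E[\sigma_K|\mathcal G_k,\pi(N)]$, we have $h_K-h_k=\mathbb EH(\sigma_K|\sigma_k)$. Put $\vartheta=y_K-y_k$. By (11), $\|\vartheta\|_4\le C_cN^{-1/2}$.

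Apply the entropy inequality to $\vartheta\cdot\varphi$ and expand $\log\sigma_k(e^{\vartheta\cdot\varphi})$. With Pinsker's inequality this gives
$$H(\sigma_K|\sigma_k)\ge\vartheta\cdot\big(\sigma_K(\varphi)-\sigma_k(\varphi)\big)-\tfrac12|\vartheta|^2-C|\vartheta|^3-C|\vartheta|^2\sqrt{H(\sigma_k|\mu)} .$$

Now $\mathbb E[\sigma_K(\varphi)|\mathcal G_K]=y_K$. The vector $y':=\mathbb E[\sigma_k(\varphi)|\mathcal G_K]$ is the average of $\nu_{k,i}(\varphi)$ over the labels unrevealed at time $K$. Given $\mathcal G_k$, these labels form a uniform $(N-K)$-subset of those unrevealed at time $k$. Hence
$$\mathbb E|y'-y_k|^2\le\frac{Ch_k}{N-K}\le\frac{C_cJ}{N^2}.$$
Taking expectations and using Cauchy–Schwarz,
$$N(h_K-h_k)\ge\tfrac12\mathbb E|v_K-v_k|^2-C_cN^{-1/2}(1+J).$$
This is (12), because $v$ is a martingale.

For every $k$ we have $|e_k|\le CJ$. Summing over $k$ therefore gives
$$H(P|\mu^N)\le e_K+\frac1{2N}\sum_{k<N}\mathbb E|v_k|^2+(Cc+C_cN^{-1/2})(1+J).\tag{13}$$

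**Step 4: the Gaussian fluctuations.** We show that
$$\frac1N\sum_{k<N}\mathbb E|v_k|^2+\mathbb E\langle S,AS\rangle-\log\det(1+A)\le\mathbb E\langle z_K,(1+A)^{-1}z_K\rangle+C(c+N^{-1/2})(1+J).\tag{14}$$

Since $A$ is diagonal, we work in one coordinate, with eigenvalue $a>-1$. Put $d_k=1+(1-t_k)a$ and $\alpha_k=a/d_k$. Then
$$\alpha_N=a,\qquad\alpha_{k+1}-\alpha_k=\alpha_k\alpha_{k+1}/N,\qquad v_k+\alpha_kB_k=z_k/d_k .$$
Also
$$\mathbb EB_{k+1}^2-\mathbb EB_k^2=\frac1N\big(2\mathbb E[B_kv_k]+\bar\nu_0(\varphi^2)\big),\qquad\bar\nu_0(\varphi^2)=1+O(\sqrt{J/N}).$$
Telescoping $\alpha_k\mathbb EB_k^2$ and using (10),
$$a\,\mathbb ES^2=\frac1N\sum_{k<N}\mathbb E\big[\alpha_k^2B_k^2+2\alpha_kB_kv_k+\alpha_k\big]+O\big(N^{-1/2}(1+J)\big).$$
Since $\frac1N\sum_{k<N}\alpha_k=\log(1+a)+O(1/N)$, completing the square gives
$$\frac1N\sum_{k<N}\mathbb Ev_k^2+a\,\mathbb ES^2-\log(1+a)=\frac1N\sum_{k<N}\frac{\mathbb Ez_k^2}{d_k^2}+O\big(N^{-1/2}(1+J)\big).$$
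For $k\le K$ we have $\mathbb Ez_k^2\le\mathbb Ez_K^2$. The terms with $k>K$ contribute at most $Cc(1+J)$. Finally, $\frac1N\sum_{k<N}d_k^{-2}=(1+a)^{-1}+O(1/N)$. This proves (14).

**Step 5: conclusion.** Put $G=e_K+\frac12\mathbb E\langle z_K,(1+A)^{-1}z_K\rangle$. By (13) and (14),
$$H(P|\mu^N)+\int U_N^A\,dP+\log Z_A\le G+(Cc+C_cN^{-1/2})(1+J).$$

Apply Lemma 9 to $\boldsymbol\nu_K$ with $s=s_K/\sqrt N$, multiply by $N$, and take expectations. By Hölder's inequality and (11), the error term is at most
$$CN^{-1/4}\|s_K-v_K\|_4\big(J+\|s_K-v_K\|_2^2\big)^{3/4}\le C_cN^{-1/4}(1+J).$$
Thus
$$2\ell G\le N\,\mathbb E\,\mathcal I_A(\boldsymbol\nu_K;s_K/\sqrt N)+C_cN^{-1/4}(1+J).$$
By (9), (11) and (10),
$$N\,\mathbb E\,\mathcal I_A(\boldsymbol\nu_K;s_K/\sqrt N)\le\big(\sqrt{I_A(P)}+C\|S-s_K\|_2\big)^2\le I_A(P)+C\sqrt c\,(1+J).$$
So (b) holds with $C\sqrt c+C_cN^{-1/4}$ in place of $\delta_N$. Let $c=c_N$ tend to zero slowly enough. ∎

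## 5. Removing a small defect

Write $\operatorname{Ent}(g^2)=\int g^2\log g^2-\int g^2\log\int g^2$.

**Lemma 10.** *Let $\mathcal D$ be a vector space of square-integrable functions on a probability space, containing the constants and stable under $g\mapsto|g|$. Let $\mathcal E:\mathcal D\to[0,\infty)$ satisfy $\mathcal E(a+bg)=b^2\mathcal E(g)$ for $a,b\in\mathbb R$, and $\mathcal E(|g|)\le\mathcal E(g)$. Suppose that*
$$\operatorname{Ent}(g^2)\le\mathcal E(g)+\delta\int g^2\quad\text{on }\mathcal D,$$
*with $\delta>0$ below a universal constant. Then $\operatorname{Ent}(g^2)\le(1+\omega(\delta))\mathcal E(g)$ on $\mathcal D$, where $\omega$ is universal and $\omega(0+)=0$.*

*Proof.* It suffices to consider $F=1+ag\ge0$ with $a>0$, $\int g=0$ and $\int g^2=1$. Put $\Phi(u)=u^2\log u^2-u^2+1\ge0$ and
$$\psi(y)=\frac{\Phi(1+y)}{y^2}=4\int_0^1(1-\tau)\big(1+\log|1+\tau y|\big)d\tau .$$
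The function $\psi$ is non-negative, continuous, increasing on $[-1,\infty)$, and $\psi(0)=2$.

Let $b=\delta^{1/4}$ and $0<t\le a\wedge b$. We have $\psi(tg)\le\psi(bg)$ where $g\ge0$, and $\psi(tg)\le2$ where $g<0$. Hence
$$\int g^2\psi(tg)\le\int g^2\psi(bg)+\sup_{|y|\le\sqrt b}|2-\psi(y)|+2\int_{\{g^2>1/b\}}g^2 .$$
The hypothesis applied to $g$ bounds the last integral by $(\mathcal E(g)+2)/\log(1/b)$. Applied to $1+bg$, it gives
$$\int g^2\psi(bg)\le b^{-2}\operatorname{Ent}\big((1+bg)^2\big)+b^2\le\mathcal E(g)+3\sqrt\delta .$$
Thus, for a universal $\omega_1=\omega_1(\delta)$ tending to $0$ with $\delta$,
$$\int g^2\psi(tg)\le\mathcal E(g)+\omega_1\big(1+\mathcal E(g)\big).\tag{15}$$
Let $t\downarrow0$. By Fatou's lemma the right side is at least $2$. So $\mathcal E(g)\ge1$ once $\omega_1\le\frac12$.

If $a\le b$, then (15) with $t=a$ gives $\operatorname{Ent}(F^2)\le\int\Phi(F)\le(1+2\omega_1)\mathcal E(F)$.

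If $a>b$, then $\delta\int F^2=\delta(1+a^2)\le2\sqrt\delta\,a^2\le2\sqrt\delta\,\mathcal E(F)$, and the hypothesis gives the result. ∎

## 6. Proofs of Theorems 1 and 2

### Proof of Theorem 1

By Proposition 4, it remains to prove the lower bounds when the minimiser is unique and $\lambda>0$. Let $\ell=\lambda$ in the exchangeable case and $\ell=\Lambda$ in the labelled case. Constants $C$ do not depend on $\varepsilon$, $N$ or $P$.

Take $(\varphi,A)$ from Lemma 5. The Poincaré inequality gives $\|w-w_\varepsilon\|_{L^2(\mu^2)}\le C\varepsilon$. By Lemma 7, (5) and (6), for small $\varepsilon$,
$$1+A>0,\qquad\mathcal I_A\ge\frac\kappa4I,\qquad\mathcal I_A\ge\frac{2\ell}{1+C\varepsilon}\,\mathcal F_A .$$
So Proposition 8 applies. First use part (a), (7) and (10) with one fixed small $\varepsilon$. For large $N$ they give
$$J\le C\big(1+I(P|M_N)\big),\qquad I(P|M_N)+\int|U_N|\,dP\le C(1+J).\tag{16}$$

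Next we compare $Z_N$ with $Z_A$. Taking $P=M_N$ in (16) gives $M_N(U_N<-T)\le C/T$. Therefore, by (7) with $P=\mu^N$,
$$(1-C/T)Z_N\le\int e^{(-U_N)\wedge T}d\mu^N\le\int e^{(-U_N^A)\wedge T}d\mu^N+Ce^T\varepsilon .$$
Under $\mu^N$, the vector $S$ converges in law to a standard Gaussian. So the last integral has $\limsup$ at most $Z_A$. Since $Z_A\ge1$, choosing $T=\frac12\log(1/\varepsilon)$ gives
$$\limsup_N\log Z_N\le\log Z_A+C/\log(1/\varepsilon).\tag{17}$$

Now $H(P|M_N)=H(P|\mu^N)+\int U_N\,dP+\log Z_N$. Combine Proposition 8(b) with (7), (16) and (17). For all sufficiently large $N$, depending on $\varepsilon$ but not on $P$,
$$2\ell\,H(P|M_N)\le I(P|M_N)+\frac C{\log(1/\varepsilon)}\big(1+I(P|M_N)\big).$$
Thus, for every $\delta>0$ and all large $N$,
$$\operatorname{Ent}_{M_N}(g^2)\le\frac{2(1+\delta)}\ell\int|\nabla g|^2dM_N+\delta\int g^2dM_N .$$
This holds on $H^1(M_N)$ in the labelled case, and on its symmetric subspace in the exchangeable case. Lemma 10 gives $\liminf\lambda_N\ge\Lambda$ and $\liminf\lambda_N^{\rm s}\ge\lambda$. ∎

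### Proof of Theorem 2

Each $\lambda_N$ is positive. So Theorem 1 and Lemma 7 show that statements 1, 2 and 3 are equivalent. If 3 holds, every stationary measure is a minimiser, and Lemma 7 gives 4.

Assume 4. Minimisers are stationary, so the minimiser $\mu$ is unique. By (6), it suffices to exclude a sequence $\nu_j=g_j^2\mu$, with $g_j\ge0$, such that $a_j:=I(\nu_j|\mu)^{1/2}>0$ and $\mathcal I(\nu_j)/a_j^2\to0$.

For $\nu=g^2\mu$ put $T(\nu)=g\nabla w\nu$ and $T_\varepsilon(\nu)=g\,(A\nu(\varphi))\cdot\nabla\varphi$. With norms in $L^2(\mu)$, and using (5),
$$\mathcal I(\nu)=\|2\nabla g+T(\nu)\|^2,\qquad\|T(\nu)-T_\varepsilon(\nu)\|\le C\varepsilon\sqrt{I(\nu|\mu)},\qquad\|T_\varepsilon(\nu)\|\le C_\varepsilon .$$
It follows that $(a_j)$ is bounded.

The functions $u_j=2(g_j-1)/a_j$ have $\|\nabla u_j\|=1$. They are bounded in $L^2$, because $\|g_j-1\|^2\le2\operatorname{Var}g_j$. Along a subsequence, $a_j\to a$ and $u_j\to u$, weakly in $H^1$ and strongly in $L^2$.

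Then $\nu_j(\varphi)/a_j=\frac12\mu(\varphi u_j(g_j+1))$ converges. So $T_\varepsilon(\nu_j)/a_j$ converges in $L^2$ for each $\varepsilon$, and hence so does $T(\nu_j)/a_j$. Since $\nabla u_j+T(\nu_j)/a_j\to0$, the gradients converge strongly and $\|\nabla u\|=1$.

If $a>0$, then $(1+au/2)^2\mu$ is a stationary measure different from $\mu$. If $a=0$, then $u$ is centred and $T(\nu_j)/a_j\to\nabla(wu)$, so $u+wu=0$. Both cases contradict 4.

Finally, suppose $W$ is positive semidefinite in the stated sense. If $\nu$ is stationary and $\hat\nu\propto e^{-W\nu}m$, then $I(\nu|\hat\nu)=0$, so $\nu=\hat\nu$. Hence
$$\mathcal F(\sigma)-\mathcal F(\nu)=H(\sigma|\nu)+\tfrac12\iint W\,d(\sigma-\nu)^{\otimes2}>0\quad\text{for }\sigma\ne\nu.$$
Thus $\nu$ is the unique minimiser. Positive semidefiniteness also gives non-degeneracy, so 4 holds. ∎

## 7. Proof of Theorem 3

Here $H$ and $I$ are relative to the uniform measure $m$, and $y=\int x\,d\bar\nu$. We use two inequalities:
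$$I\ge2(n-1)H,\qquad H\ge\frac n2|y|^2 .$$
The first is the sharp LSI on the sphere [MW, We]. The second follows from $\int e^{\theta\cdot x}dm\le e^{|\theta|^2/(2n)}$, which holds by comparison of moments with a Gaussian.

Coordinate functions are eigenfunctions of $-\Delta$ with eigenvalue $n-1$. Integrating by parts,
$$\mathcal I_\beta=I-2\beta(n-1)|y|^2+\beta^2\int|\nabla(y\cdot x)|^2d\bar\nu .\tag{18}$$
Put $F_\beta=H-\frac\beta2|y|^2$. For $\beta<n$, the measure $m$ is the unique minimiser and $\mathcal F=F_\beta$.

**The case $\beta\ge n$.** The stationary measure $m$ fails the non-degeneracy condition at $g=x_1$. By Theorems 1 and 2, both limits vanish.

**The case $0\le\beta<n$.** Fix a mixture and put
$$q(\beta)=\mathcal I_\beta-2(n-1)(1-\beta/n)F_\beta .$$
This is a polynomial of degree at most two, with
$$q(0)=I-2(n-1)H\ge0,\qquad q'(0)=(n-1)\Big(\frac2nH-|y|^2\Big)\ge0,\qquad q(n)=\mathcal I_n\ge0 .$$
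Whether $q$ is convex or concave, it is non-negative on $[0,n]$. Hence $\Lambda\ge(n-1)(1-\beta/n)$. Testing on $(1+tx_1)m$ with $t\to0$ gives $\lambda\le(n-1)(1-\beta/n)$. So both limits equal this value.

**The case $\beta<0$.** By (18), $\mathcal I_\beta\ge2(n-1)F_\beta$. The equal mixture of $(1\pm tx_1)m$ has $y=0$, and its ratio tends to $n-1$ as $t\to0$. So $\Lambda=n-1$.

**The strict inequality.** Let $n=2$ and $\beta=-1$. Let $\nu=g^2m$ with $g\ge0$, and let $g_k$ be the Fourier coefficients of $g$. Put
$$T=\sum_{|k|\ge2}k^2|g_k|^2,\qquad\delta=I-2H .$$
Then $I=8|g_1|^2+4T$. Weissler's inequality [We] states that $\operatorname{Ent}_m(g^2)\le2\sum_k|k||g_k|^2$. It gives $\delta\ge2T$.

We claim that $|g_1|\le|y|+\sqrt T$. This is trivial if $T\ge1$. Otherwise, since $|g_k|\le g_0$, we have $1=\sum|g_k|^2\le3g_0^2+T/4$, so $g_0\ge\frac12$. Moreover,
$$|y|=\Big|2g_0g_1+2\sum_{k\ge2}g_kg_{1-k}\Big|\ge2g_0\Big(|g_1|-\sum_{k\ge2}|g_k|\Big),\qquad\sum_{k\ge2}|g_k|\le\sqrt T .$$
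This proves the claim.

It follows that $I\le16|y|^2+20T\le16|y|^2+10\delta$. Therefore
$$2\mathcal F=2H+|y|^2\le I+|y|^2\le17(|y|^2+\delta).$$
By (18), $\mathcal I-2\mathcal F\ge\delta+|y|^2\ge2\mathcal F/17$. Hence $\lambda\ge18/17$. ∎
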